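\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz-cd,hyperref}
\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\ld}{{}^L}
\newcommand{\co}{\colon}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Hk}{\mathscr{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
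\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cInd}{c-Ind}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{Modular functoriality in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feng proved that Tate cohomology for an automorphism of prime order $\ell$ realizes functoriality of Fargues--Scholze parameters modulo $\ell$. We prove a characteristic zero form of this theorem for every unramified twisted Levi subgroup $H$ of every reductive $p$-adic group $G$. On the very regular elements of $H$, the character of any irreducible complex representation of $G$ is a combination of characters of $H$ whose parameters transfer to the right inertial class. Conversely, every irreducible complex representation of $H$ has a lift to $G$ in the right inertial class. For irreducible parameters both transfers are exact. There is no hypothesis on $p$, and no construction of supercuspidal representations is used.
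\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Modular functoriality}
Let $E$ be a finite extension of $\Q_p$ with residue field $\F_q$, and let $G$ be a reductive group over $E$. Fargues--Scholze \cite{FS} attach a semisimple $L$-parameter $\rho_\Pi$ to each irreducible smooth representation $\Pi$ of $G(E)$, with coefficients in $\CC$ or in $\ol\F_\ell$ for $\ell\neq p$.

Suppose that $\sigma$ is an automorphism of $G$ of prime order $\ell\ne p$, and that $H=G^\sigma$ is connected. Feng constructed a \emph{$\sigma$-dual homomorphism} $\ld\psi\co\ld H\to\ld G$ over $\ol\F_\ell$ and proved the following conjecture of Treumann--Venkatesh \cite{TV}.

\begin{thm}[{\cite[Theorem 1.3.1]{Fen}}]\label{thm: Feng}
Let $\Pi$ be an irreducible $\ol\F_\ell$-representation of $G(E)$ fixed by $\sigma$, with Frobenius twist $\Pi^{(\ell)}$. Every irreducible subquotient $\pi$ of the Tate cohomology $\rT^i(\Pi)$ satisfies $\rho_{\Pi^{(\ell)}}\sim(\ld\psi\circ\rho_\pi)^{\mathrm{ss}}$.
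\end{thm}

For complex representations this theorem gives a congruence, which forgets the pro-$\ell$ part of inertia. It also needs $H$ to be cut out by an automorphism of prime order defined over $E$. The aim of this paper is to remove both limitations when $H$ is an \emph{unramified twisted Levi subgroup}, that is, the centralizer of an unramified $E$-torus of $G$. The fixed group of an inner automorphism of order $\ell$ has this form as soon as $\ell$ is large in terms of $\dim G$.

In characteristic zero the role of Tate cohomology is played by the character $\Theta_\Pi$. Indeed, let $\sigma$ be conjugation by an element $s\in G(E)$ of order $\ell$, and suppose that $\Pi$ has a stable lattice $L$ over an unramified extension of $\Z_\ell$. On the compact elements $y\in H(E)$ of pro-order prime to $\ell$, the function $\Theta_\Pi(sy)$ is then the Brauer character of $\rT^0(L)-\rT^1(L)$.

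\subsection{The main theorem}
Let $H\subset G$ be an unramified twisted Levi subgroup. A compact element $h$ has a prime-to-$p$ part $h_{p'}$, which is of finite order. Define the set of \emph{very regular} elements
\[
\Omega=\{h\in H(E)\text{ compact}\ :\ Z_G(h_{p'})^\circ\subset H\}.
\]
It contains the elements $sy$ above. Over an unramified extension $H$ becomes a Levi subgroup, so there is a standard embedding $\wh H\rtimes I_E\to\wh G\rtimes I_E$, where $I_E\subset W_E$ is the inertia group. An $L$-embedding $\ld H\to\ld G$ extending it will be called \emph{unramified}.

Write $\rho\sim\rho'$ for conjugacy of parameters. We call $\rho$ and $\rho'$ \emph{inertially equivalent}, and write $\rho\approx\rho'$, if after conjugation
\[
\rho'|_{I_E}=\rho|_{I_E}\qquad\text{and}\qquad\rho'(\Fr)\in Z_{\wh G}(\rho(I_E))^\circ\cdot\rho(\Fr),
\]
where $\Fr$ is a Frobenius element. This is the analogue for parameters of lying in the same Bernstein component. A parameter is \emph{irreducible} if it factors through no proper parabolic subgroup of $\ld G$.

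\begin{thm}\label{thm: main}
There is an unramified embedding $j\co\ld H\to\ld G$, depending only on $G$ and $H$, with the following property. For every irreducible complex representation $\Pi$ of $G(E)$ there are irreducible complex representations $\pi_i$ of $H(E)$, finitely many in each Bernstein component, and $c_i\in\CC$, such that
\begin{equation}\label{eq: main}
\Theta_\Pi|_\Omega=\sum_ic_i\,\Theta_{\pi_i}|_\Omega\qquad\text{and}\qquad\rho_\Pi\approx j\circ\rho_{\pi_i}\ \text{ for all }i.
\end{equation}
If $\rho_\Pi$ is irreducible, then the $\pi_i$ can be chosen so that $\rho_\Pi\sim j\circ\rho_{\pi_i}$.
\end{thm}

The identity in \eqref{eq: main} is one of distributions, and each test function sees finitely many terms.

\begin{example}
Let $H=T$ be an unramified maximal torus. Then the sum is finite, and it runs over characters $\theta$ of $T(E)$ with $j\circ\rho_\theta\approx\rho_\Pi$. So if $\Theta_\Pi$ is non-zero at a single very regular element of $T(E)$, then $\rho_\Pi$ is inertially equivalent to a parameter that factors through $\ld T$.
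\end{example}

\subsection{Further results}
Feng also showed that lifts along $\ld\psi$ exist modulo $\ell$ \cite[Theorem 1.4.1]{Fen}. This too has a form in characteristic zero, which holds even when $\Omega$ is empty.

\begin{thm}\label{thm: lifts}
Let $j$ be as in Theorem \ref{thm: main}. For every irreducible complex representation $\pi$ of $H(E)$ there is an irreducible complex representation $\Pi$ of $G(E)$ with $\rho_\Pi\approx j\circ\rho_\pi$. If $j\circ\rho_\pi$ is irreducible, then there is a supercuspidal $\Pi$ with $\rho_\Pi\sim j\circ\rho_\pi$.
\end{thm}

\begin{remark}[Sharpness]
(1) Neither theorem holds with $\sim$ in place of $\approx$ for all parameters. Let $G(E)$ be the unit group of the quaternion division algebra and let $H$ be its unramified maximal torus. The trivial character of $G(E)$ does not vanish on $\Omega$, but its parameter $|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$ does not factor through $\ld H$. The trivial character of $H(E)$ gives a sum of two characters whose ratio is quadratic, and by \cite{HKW} this is not the parameter of a representation of $G(E)$.

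(2) Theorem \ref{thm: main} fails for ramified twisted Levi subgroups. For odd $p$, a ramified maximal torus $H\subset\PGL_2$ is the connected centralizer of an involution, so $\Omega\neq\emptyset$. Every parameter factoring through $\ld H$ is ramified, so \eqref{eq: main} is false for the trivial representation.
\end{remark}

We do not treat outer automorphisms or local fields of positive characteristic. Also, the proof selects $j$ from a finite set indexed by $\pi_0(Z(\wh H)^{I_E})$, and we do not determine which member it is. There is nothing to determine if $G$ is simply connected or $H$ is an unramified torus, and the choice never affects restrictions to inertia.

\subsection{Methods}
Let $F/E$ be unramified of large prime degree $m$, with Galois group $\tw\sigma$. After an easy reduction, $H_F$ is the centralizer of an element $s$ of very large prime order $\ell$. Brauer homomorphisms then give three sides of a square
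\[
\begin{tikzcd}[column sep=huge]
G(F)\ar[r,"{\Br_s\ (\mathrm{mod}\ \ell)}"]\ar[d,"{\Br_\sigma\ (\mathrm{mod}\ m)}"']&H(F)\ar[d,"{\Br_\sigma\ (\mathrm{mod}\ m)}"]\\
G(E)\ar[r,dashed]&H(E)
\end{tikzcd}
\]
and Feng's theorem controls parameters along each of them. The difficulty is that the arrows live in different characteristics, so they cannot be composed as operations on representations.

For Theorem \ref{thm: main} we compose them as operations on invariant distributions. A $p$-adic form of Brauer's second main theorem moves the top arrow into characteristic zero. Orbital integrals allow us to travel up the left arrow. The element $s$ is then removed by a further use of modular functoriality, at each prime dividing the order of $h_{p'}$. This proves the theorem modulo $m$, for infinitely many $m$.

For Theorem \ref{thm: lifts} we need a $\sigma$-stable Bernstein component of $G(F)$ in a given sum of $\ell$-blocks. Using elliptic inner products, we attach to each component of $H(F)$ a canonical non-empty set of components of $G(F)$, whose size is bounded in terms of $\dim G$. A group of large prime order acts trivially on such a set.

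\subsection{Related work}
The closest results are those of Cotner--Feng \cite{CFa,CFb} and Cotner \cite{Cot}. It was their idea to create torsion by an unramified base change of large prime degree, and to combine several primes through Scholze's independence of $\ell$ \cite{Sch}. The square above is theirs. They traverse it by computing Tate cohomology explicitly, for Yu's cuspidal representations and in depth zero. For such representations they obtain a descent to suitable unramified twisted Levi subgroups that respects inertial parameters \cite[\S1.3]{CFb}, and a comparison with Kaletha's parametrization, which we do not attempt. What is new here is that $p$, $G$, $H$ and the representation are arbitrary, and that functoriality takes the form of a character identity. Very regular elements have been used to recognize tame supercuspidal representations by Chan--Oi \cite{CO}, following Henniart.

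For finite reductive groups, the analogue of \eqref{eq: main} comes from the character formula for Lusztig restriction. Brou\'e--Michel \cite{BM} deduced from that formula that Brauer homomorphisms respect Lusztig series, and we argue in the opposite direction. We borrow three other ideas from finite groups: Puig's approach to generalized decomposition numbers \cite{Pui}, the Brou\'e--Puig multiplication of characters by functions of the $\ell$-part \cite{BP}, and the Brauer--Suzuki method of exceptional characters. The problem solved in \S\ref{sec: lifts} resembles the one solved for finite groups in \cite{MNS}.

\subsection{Organization of the paper}
After fixing notation in \S\ref{sec: notation}, we relate Brauer homomorphisms to complex characters in \S\ref{sec: Brauer}. In \S\ref{sec: idempotents} we recast modular functoriality in terms of central idempotents and choose the primes $m$ and $\ell$. Theorem \ref{thm: main} is proved in \S\ref{sec: identity} and Theorem \ref{thm: lifts} in \S\ref{sec: lifts}.

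\section{Notation}\label{sec: notation}

\subsection{Reductive groups}\label{ssec: groups}
The letter $F$ denotes a finite extension of $\Q_p$. Reductive groups are connected. We write $W$ for the absolute Weyl group of $G$ and $A_G$ for its maximal split central torus. An element $g\in G(F)$ is \emph{compact} if it lies in a compact subgroup. It then has an $r$-part $g_r$ for each prime $r$, and $g=g_{p'}g_p$. We call $g$ \emph{$r$-regular} if it is compact and $g_r=1$.

If $t\in G(F)$ has finite order $n$, then $\pi_0(Z_G(t))$ is a subquotient of $W$, and each prime dividing its order divides $n$ \cite{Ste}. A prime $\ell>\dim G+1$ divides neither $|W|$ nor the degree of the splitting field of a torus in $G$, because an automorphism of order $\ell$ of a lattice requires rank at least $\ell-1$. For such $\ell$, the centralizer of a finite abelian $\ell$-subgroup of $G(F)$ is therefore connected reductive of maximal rank.

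\subsection{Coefficients}
We fix $\sqrt q\in\CC$ and, for each prime $r\neq p$, an identification $\CC=\ol\Q_r$. Representations are smooth, and complex unless we say otherwise. For a closed subgroup $\sG\subset G(F)$, let $\Hk(\sG;R)$ be the algebra of locally constant, compactly supported $R$-valued measures, and put $\Hk(\sG)=\Hk(\sG;\CC)$. The Haar probability measure of a compact subgroup $K$ is $e_K$.

An \emph{idempotent of $G(F)$} is an idempotent $e$ of the complex Bernstein center. It is a sum of the idempotents $e_{\mf s}$ of certain Bernstein components, and for these we write $\mf s\subset e$. It is \emph{$r$-integral} if it preserves $\Hk(G(F);\ol\Z_r)$, in which case $\ol e$ denotes its reduction.

\subsection{Traces}\label{ssec: traces}
A \emph{trace} on $\sG$ is a linear form on its Hecke algebra that kills commutators, or equivalently an invariant distribution. Let $\cC(\sG)$ be the image in the cocenter of $\Hk(\sG)$ of the measures supported on compact elements. It is spanned by the $ge_K$, with $g$ compact and $K$ an open pro-$p$ subgroup normalized by $g$. Its dual $\cD(\sG)$ is the space of traces supported on compact elements, and we give it the weak topology. For $\sG=G(F)$ we use three standard facts.
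\begin{enumerate}
\item[(T1)] A measure killed by all irreducible characters, or by all strongly regular orbital integrals, is a sum of commutators \cite[Theorem 0]{Kaz}.
\item[(T2)] The space $\cC(\sG)$ is the span of the classes of all idempotents in $\Hk(\sG)$ \cite{BB,Dat}. Hence idempotents of $G(F)$ act on $\cC(\sG)$ and $\cD(\sG)$.
\item[(T3)] The Grothendieck group of a Bernstein component is spanned by finitely many families $i_P^G(\tau\otimes\chi)$, with $\tau$ irreducible and $\chi$ running over unramified characters \cite{BDK}. Hence $e_{\mf s}\cD(\sG)$ is spanned by the restrictions of finitely many irreducible characters.
\end{enumerate}
Let $\gamma$ be strongly regular with centralizer $T$, and give the maximal pro-$p$ subgroup of $T(F)$ volume $1$. If $f$ is bi-invariant under an open pro-$p$ subgroup $K$, and is viewed as a function by giving $K$ volume $1$, then its orbital integral is
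\begin{equation}\label{eq: orbital}
O_\gamma(f)=\sum_{g\in K\backslash G(F)/T(F)}f(g\gamma g^{-1})\,\mathrm{vol}(T(F)\cap g^{-1}Kg)^{-1}.
\end{equation}
In particular $O_\gamma$ is defined over $\Z[1/p]$.

\subsection{Parameters}\label{ssec: parameters}
Parameters are viewed both as cocycles and as sections of $\ld G\to W_F$. They are trivial on an open subgroup of inertia, but need not be semisimple. For complex $\Pi$, the parameter $\rho_\Pi$ is the same for all identifications $\CC=\ol\Q_r$ \cite[Theorem 1.1]{Sch}. The correspondence is compatible with class field theory, twisting, central characters, parabolic induction, Weil restriction, and maps that are isomorphisms on adjoint groups \cite[Theorem I.9.6]{FS}. In particular the inertial class of $\rho_\Pi$ is constant on each Bernstein component, so an inertial class $\mf c$ defines an idempotent $e_{\mf c}$. The inertial classes are the connected components of the space of complex parameters, since cocycles of a finite group are rigid.

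Suppose that $\rho$ is irreducible, and put $Z=Z_{\wh G}(\rho(I_E))^\circ$. The fixed group of $\rho(\Fr)$ in $Z$ is finite modulo $Z(\wh G)$. So $Z$ is a torus, generated by $(Z(\wh G)^{W_E})^\circ$ and the commutators with $\rho(\Fr)$. Every $\rho'\approx\rho$ is therefore conjugate to the twist of $\rho$ by an unramified character of $G(E)$. Such characters are trivial on compact elements. Thus the last sentences of Theorems \ref{thm: main} and \ref{thm: lifts} follow from the rest.

The standard embedding $i\co\wh H\rtimes I_E\to\wh G\rtimes I_E$ is defined by a parabolic subgroup $P$ with Levi factor $H$ over an unramified extension, and its conjugacy class does not depend on $P$ \cite[\S3]{Bor}. Comparing $P$ with its Frobenius conjugate shows that unramified embeddings exist over $\ol\Q$. The values at $\Fr$ of any two differ by an element of $Z(\wh H)^{I_E}$.

\section{Brauer homomorphisms and characters}\label{sec: Brauer}

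In this section $\ell\neq p$ is any prime, $\cO=\ol\Z_\ell$ has maximal ideal $\mf m$ and residue field $k$, and $\sG=G(F)$. The goal is Theorem \ref{thm: second main}, which describes the action of an $\ell$-integral idempotent on complex traces. Parameters play no role.

\subsection{Restriction of traces}
For a closed subgroup $\sH\subset\sG$, let $\Omega(\sH)$ be the set of compact $h\in\sH$ with $Z_G(h_{p'})^\circ(F)\subset\sH$.

\begin{lemma}\label{lem: restriction}
The set $\Omega(\sH)$ is open and closed in $\sH$. For each trace $\Theta$ on $\sG$ there is a unique trace $\Theta|_\sH$ supported on $\Omega(\sH)$ such that
\[
\Theta|_\sH(he_{K\cap\sH})=\Theta(he_K)
\]
whenever $h\in\Omega(\sH)$ normalizes the open pro-$p$ subgroup $K\subset\sG$. If $\sH=H(F)$ with $H$ reductive of maximal rank, then $\Theta_\Pi|_\sH$ is given by the restriction of the function $\Theta_\Pi$ to $\Omega(\sH)$.
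\end{lemma}

\begin{proof}
Let a compact element $h\in\sH$ normalize $K$, and put $t=h_{p'}$. By the Schur--Zassenhaus theorem, the prime-to-$p$ part of any element of $hK$ is $K$-conjugate to $t$, and it equals $t$ exactly on $hK^t$. So $he_K$ is the average of the $K$-conjugates of $he_{K^t}$. The same holds with $K\cap\sH$ in place of $K$, which gives the first assertion. If $h\in\Omega(\sH)$, then $K^t\subset\sH$ by \S\ref{ssec: groups}. Hence $he_K$ is also the average of the $K$-conjugates of $he_{K\cap\sH}$.

Any $f\in\Hk(\sH)$ supported on $\Omega(\sH)$ is a combination of measures $he_{K\cap\sH}$, with $K$ as small as we like. Thus for every compact open $J\subset\sG$, the average $f^J$ of the $J$-conjugates of $f$ lies in $\Hk(\sG)$. The number $\Theta(f^J)$ does not change when $J$ shrinks, and we take it as $\Theta|_\sH(f)$. The last assertion follows from Fubini's theorem and the local integrability of $\Theta_\Pi$.
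\end{proof}

Let $x\in\sG$ have $\ell$-power order, with centralizer $\sC$. If $y\in\sC$ is $\ell$-regular, then $xy\in\Omega(\sC)$. So there is a trace $d_x\Theta$ on $\sC$, supported on the $\ell$-regular elements, with
\begin{equation}\label{eq: dx}
d_x\Theta(ye_{K^x})=\Theta(xye_K)
\end{equation}
whenever $x$ and $y$ normalize $K$. The maps $d_x$ are weakly continuous, and together they are injective on $\cD(\sG)$.

\subsection{The Brauer homomorphism}\label{ssec: Br}
Let $Q$ be a finite $\ell$-group of continuous automorphisms of $\sG$, and $K$ a $Q$-stable open pro-$p$ subgroup. Since $\ell\ne p$, we have $(\sG/K)^Q=\sG^Q/K^Q$ and $(K\backslash\sG/K)^Q=K^Q\backslash\sG^Q/K^Q$. View bi-invariant measures as functions by giving $K$ and $K^Q$ volume $1$. Restriction of functions then defines
\[
\Br_Q\co\Hk(\sG;\cO)^Q\to\Hk(\sG^Q;k),
\]
as in \cite[\S4]{TV}. Non-trivial $Q$-orbits contribute zero to any sum modulo $\ell$, so $\Br_Q$ is independent of $K$ and multiplicative. It is surjective, and its kernel is spanned by $\mf m\Hk(\sG;\cO)^Q$ and the relative traces from proper subgroups of $Q$. If $g\in\sG^Q$ normalizes $K$, then $\Br_Q(ge_K)=ge_{K^Q}$.

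It follows that a $Q$-invariant $\ell$-integral idempotent $e$ gives a central idempotent $\Br_Q(e)$ over $k$. This operation is transitive along normal subgroups of $Q$. If $|Q|=\ell$, then
\begin{equation}\label{eq: Tate}
\rT^0(e\cdot k[\sG/K])=\Br_Q(e)\cdot k[\sG^Q/K^Q].
\end{equation}
Likewise a $Q$-invariant $\cO$-valued trace $\Theta$ gives a $k$-valued trace $\Br_Q\Theta$, defined by $\Br_Q\Theta(\Br_Qf)=\Theta(f)\bmod\mf m$. We have $\Br_Q(e\Theta)=\Br_Q(e)\Br_Q\Theta$. All this applies to closed subgroups of $\sG$ as well. We write $\Br_x$ when $Q$ is generated by conjugation by $x$.

Let $P=MU$ be a parabolic subgroup. Define $e^M$ by declaring that $\mf s\subset e^M$ if the component induced from $\mf s$ lies in $e$.

\begin{lemma}\label{lem: parabolic}
Suppose that $Q$ preserves $M(F)$, $U(F)$ and the $\ell$-integral idempotent $e$. Then $e^M$ is $\ell$-integral, and $\Br_Q(e)$ and $\Br_Q(e^M)$ induce the same operator on $C_c^\infty(U(F)^Q\backslash\sG^Q;k)$.
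\end{lemma}

\begin{proof}
The representation $C_c^\infty(U(F)\backslash\sG)$ is parabolically induced from $C_c^\infty(M(F))$. So $e$, which acts by convolution on the right, agrees with the operator induced by $e^M$, which is a convolution on the left. Restricting $\cO$-valued functions to $M(F)$ shows that $e^M$ is $\ell$-integral. As $U(F)$ is a union of $Q$-stable pro-$p$ groups, the fixed set of $Q$ in $U(F)\backslash\sG$ is $U(F)^Q\backslash\sG^Q$. Restriction of $Q$-invariant functions to this set is surjective, and modulo $\mf m$ it turns each convolution into the convolution by the Brauer image.
\end{proof}

\subsection{Integral representations}
Let $K$ belong to the cofinal family of open pro-$p$ subgroups for which the irreducible $\Pi$ with $\Pi^K\ne0$ form a finite union of Bernstein components. Let $Z_K$ be the center of $e_K\Hk(\sG;\cO)e_K$. By \cite[Theorems 1.1, 1.2 and Corollary 1.6]{DHKM}, this algebra is finite over $Z_K$, which is finitely generated over $\cO$. Moreover such a $\Pi$ is integral if and only if $Z_K$ acts through $\cO$, if and only if its supercuspidal support is integral.

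\begin{lemma}\label{lem: density}
The characters of integral irreducible representations span a dense subspace of $\cD(\sG)$.
\end{lemma}

\begin{proof}
Let $f\in e_K\Hk(\sG;\cO)e_K$ be killed by these characters. Consider the families in (T3) for the components of level $K$. If $Z_K$ acts through $\cO$ on one member of a family, then it does so on all integral unramified twists of that member. These are Zariski dense, so the whole family kills $f$.

The remaining families have closed image in the spectrum of $Z_K[1/\ell]$. Let $J\subset Z_K$ be the ideal of that image. The flat, finitely generated $\cO$-algebra $Z_K/J$ has no $\cO$-point, so $\ell$ is invertible in it. Choose $z\in J\cap(1+\ell Z_K)$. Every irreducible character kills $zf$, so by (T1) we have $f=(1-z)^nf$ in the cocenter for all $n$. By \eqref{eq: orbital}, each $O_\gamma(f)$ lies in $\ell^n\cO$ for all $n$, hence vanishes. By (T1) again, $f$ is zero in the cocenter.
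\end{proof}

\begin{lemma}\label{lem: lifting}
Every idempotent in the Bernstein center of $\sG$ over $k$ is the reduction of a unique $\ell$-integral idempotent.
\end{lemma}

\begin{proof}
Work at level $K$, and replace $\cO$ by a sufficiently large finite extension of $\Z_\ell$. The given idempotent lifts uniquely to a central idempotent $\hat e$ of the $\ell$-adically completed Hecke algebra, whose center is the completion $\wh Z_K$. Thus $\hat e$ is an analytic function on the integral points of the Bernstein variety. In each component these points are the image of the affinoid of integral unramified characters of a Levi subgroup, which is connected and non-empty. So $\hat e$ is constant there. Let $e\in Z_K[1/\ell]$ be the unique idempotent with the same values. Then $e=\hat e$ in $\wh Z_K[1/\ell]$, whence $e\in Z_K[1/\ell]\cap\wh Z_K=Z_K$. By uniqueness these lifts are compatible as $K$ varies.
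\end{proof}

\subsection{Brauer's second main theorem}
Let $\sC\subset\sG$ be the centralizer of an element of finite order. An irreducible $k$-representation $\pi$ of $\sC$ is admissible \cite[II.2.8]{Vig}. Its \emph{Brauer character} is the trace $\beta_\pi\in\cD(\sC)$, supported on $\ell$-regular elements, for which $\beta_\pi(ye_K)$ is the usual Brauer character of $y$ on $\pi^K$ (compare \cite{DatJL}). For an idempotent $b$ in the Bernstein center of $\sC$ over $k$, let $\cB(b)$ be the closed span of the $\beta_\pi$ with $b\pi=\pi$.

We use a theorem of L\"uck \cite[\S1]{Luc}, which builds on \cite{BL}: for a closed subgroup $\sC$ of a reductive $p$-adic group, $K_0(\Hk(\sC;k))[1/\ell]$ is generated by the images of $K_0(\Hk(J;k))[1/\ell]$, as $J$ runs over the compact open subgroups of $\sC$.

\begin{lemma}\label{lem: independence}
We have $\cB(b)\cap\cB(1-b)=0$.
\end{lemma}

\begin{proof}
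Let $f$ be a measure supported on $\ell$-regular elements. It is a combination of idempotents supported on compact open subgroups of pro-order prime to $\ell$. So there are finitely generated projective $k$-representations $P_i$ and $c_i\in\CC$ with $\beta_\pi(f)=\sum c_i\dim\Hom(P_i,\pi)$ for all $\pi$. By L\"uck's theorem we may write
\[
\sum_ic_i[bP_i]=\sum_nc_n'[\cInd_{J_n}^\sC R_n]\quad\text{in }K_0\otimes\CC,
\]
with $R_n$ a finite-dimensional projective representation of a compact open subgroup $J_n$. Let $\chi_n$ be the character of the projective lift of $R_n$, and put $f'=\sum c_n'\ol{\chi_n}e_{J_n}$. By Brauer's orthogonality relations, $\beta_\pi(f')=\sum c_i\dim\Hom(bP_i,\pi)$. This is $\beta_\pi(f)$ if $b\pi=\pi$, and $0$ otherwise. Any $\Theta$ in the intersection therefore satisfies $\Theta(f)=\Theta(f')=0$.
\end{proof}

\begin{thm}\label{thm: second main}
Let $e$ be an $\ell$-integral idempotent of $\sG$ and let $\Theta\in\cD(\sG)$. Then $e\Theta=\Theta$ if and only if $d_x\Theta\in\cB(\Br_xe)$ for every $x\in\sG$ of $\ell$-power order. In particular, $\cB(\ol e)\subset e\cD(\sG)$.
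\end{thm}

\begin{proof}
Suppose that $e\Theta=\Theta$. By Lemma \ref{lem: density} we may assume that $\Theta=\Theta_\Pi$, with $\Pi$ integral and $e\Pi=\Pi$. Fix $x$ and finitely many pairs $(y_n,K_n)$ as in \eqref{eq: dx}. It suffices to find a combination of the $\beta_\pi$ with $\Br_x(e)\pi=\pi$ that agrees with $d_x\Theta$ on the measures $y_ne_{K_n^x}$.

Choose an open $K\subset\bigcap K_n$ normalized by $x$. Replace $\cO$ by the ring of integers of a large finite extension of $\Q_\ell^{\mathrm{ur}}$, and let $L\subset\Pi^K$ be a lattice stable under $\cA=e_K\Hk(\sG;\cO)e_K$. Let $B\subset\End(L)$ be the image of the fixed algebra $\cA^x$. It is finite over a henselian ring, and $x$ is central in it. Let $\mf a\subset B$ be the image of the ideal of relative traces from proper subgroups of $\tw x$. A simple $B$-module $S$ corresponds to a primitive idempotent $i_S\in B$, unique up to conjugacy. Put $d_S=\tr(x\mid i_SL)$. Decomposing an idempotent $a\in B$ into primitive ones gives
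\begin{equation}\label{eq: decomposition}
\tr(xa\mid L)=\sum_Sd_S\dim(aS).
\end{equation}

If $\mf aS\ne0$, then $i_S\mf ai_S$ is not contained in the radical of the local ring $i_SBi_S$, so $i_S\in\mf a$. By Higman's criterion $i_SL$ is then projective relative to the proper subgroup $\tw{x^\ell}$, and Green's theorem on zeros of characters \cite[(19.27)]{CR} gives $d_S=0$. If $\mf aS=0$, then by \S\ref{ssec: Br} we have $S=\pi^{K^x}$ for an irreducible $k$-representation $\pi$ of $Z_\sG(x)$. Moreover $\Br_x(e)\pi=\pi$, since $e$ acts as $1$ on $L$. Apply \eqref{eq: decomposition} to the projectors onto the eigenspaces of $y_ne_{K_n}$, which lie in $\cA^x$. We obtain $\Theta_\Pi(xy_ne_{K_n})=\sum_Sd_S\,\beta_\pi(y_ne_{K_n^x})$, with coefficients independent of $n$, as required.

Conversely, suppose that all $d_x\Theta$ lie in $\cB(\Br_xe)$. By what we have proved, $d_x(\Theta-e\Theta)$ lies both in $\cB(\Br_xe)$ and in $\cB(1-\Br_xe)$. It vanishes for all $x$ by Lemma \ref{lem: independence}, so $\Theta=e\Theta$. Finally, an element of $\cB(\ol e)$ is fixed by $d_1$ and killed by the other $d_x$.
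\end{proof}

\section{Idempotents attached to $L$-parameters}\label{sec: idempotents}

We now bring in modular functoriality. Its output for the rest of the paper is contained in Propositions \ref{prop: remove s} and \ref{prop: square}.

\subsection{Excursion idempotents}
Let $r\ne p$ be a prime. An excursion operator has a value at each parameter, namely the value of a $\wh G$-invariant polynomial at $(\rho(\gamma_1),\dots,\rho(\gamma_n))$ for certain $\gamma_i\in W_F$.

\begin{defn}
Let $\eps$ be a $\{0,1\}$-valued function on the parameters of $G$ over $\CC$ and over $\ol\F_r$. We call $\eps$ \emph{$r$-algebraic} if, given finitely many parameters, some excursion operator over $\ol\Z_r$ agrees with $\eps$ at all parameters whose restriction to inertia is conjugate to that of one of them.
\end{defn}

Such an $\eps$ is constant on inertial classes, so there is an idempotent $e_\eps$ acting on each $\Pi$ by $\eps(\rho_\Pi)$.

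\begin{example}\label{ex: trivial on D}
Let $D\subset I_F$ be a closed subgroup of pro-order prime to $r$ that acts trivially on $\wh G$. The characteristic function of the parameters trivial on $D$ is $r$-algebraic. Indeed, fix $\wh G\subset\GL_n$ over $\Z$. On parameters trivial on an open normal subgroup $D_0\subset D$, this function is
\[
\det\Bigl([D:D_0]^{-1}\sum_{\gamma\in D/D_0}\rho(\gamma)\Bigr).
\]
\end{example}

Let $\Phi$ be the Frobenius endomorphism of $\ld G$ over $\ol\F_r$ defined in \cite[\S8.5]{Fen}. It is the usual Frobenius of $\wh G$, multiplied by an unramified central cocycle that is trivial if $\sqrt q\in\F_r$. It is bijective on points.

\begin{prop}\label{prop: excursion idempotents}
Let $\eps$ be $r$-algebraic.
\begin{enumerate}
\item The idempotent $e_\eps$ is $r$-integral, and it acts on each irreducible $\ol\F_r$-representation $\pi$ by $\eps(\rho_\pi)$.
\item Let $\sigma$ be an automorphism of order $r$ with connected fixed group $H$. Let $V$ be a finitely generated $\ol\F_r$-representation of $G(F)\rtimes\tw\sigma$ on which $e_\eps$ acts by a scalar $c$. Then $\eps(\Phi^{-1}\circ\ld\psi\circ\rho_\pi)=c$ for every irreducible subquotient $\pi$ of $\rT^0(V)$.
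\item If $\sigma$ fixes $e_\eps$, then $\Br_\sigma(e_\eps)$ acts on each irreducible $\ol\F_r$-representation $\pi$ of $H(F)$ by $\eps(\Phi^{-1}\circ\ld\psi\circ\rho_\pi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Only finitely many Bernstein components have vectors fixed by a given open pro-$p$ subgroup $K$. So there is an excursion operator $a$ over $\ol\Z_r$ that acts as $e_\eps$ at level $K$ and agrees with $\eps$ at any one prescribed parameter over $\ol\F_r$. This proves (1). For (2), take $K$ such that $V^K$ generates $V$, so that $a-c$ kills $V$. The general form \cite[Theorem 9.1.1]{Fen} of Theorem \ref{thm: Feng} states that $\ld\psi$ carries the support of $\rT^0(V)$ over the excursion algebra into the image under $\Phi$ of the support of $V$. Hence $a-c$ vanishes at $\Phi^{-1}\circ\ld\psi\circ\rho_\pi$. Part (3) follows from (2) and \eqref{eq: Tate}, applied to $e_\eps$ and $1-e_\eps$.
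\end{proof}

\subsection{The $\sigma$-dual homomorphism of an inner automorphism}
We need only coarse information about $\ld\psi$. Calculations of this kind are also made in \cite{CFb}.

\begin{lemma}\label{lem: psi}
Let $\sigma$ be inner of order $r$, with connected fixed group $H$. Let $T\subset H$ be a maximal torus that lies in a Borel subgroup $B$ of $G$, both defined over a finite extension $F'/F$.
\begin{enumerate}
\item After conjugation, $\ld\psi(h\rtimes\gamma)=\phi(h)\rtimes\gamma$ for all $\gamma\in I_{F'}$, where $\phi\co\wh H\to\wh G$ is injective on points.
\item If $H$ is an unramified twisted Levi subgroup, then $\Phi^{-1}\circ\ld\psi$ is conjugate to an unramified embedding.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(B,T)$ is $\sigma$-stable. By \cite[Lemma 6.5.2 and Proposition 6.5.3]{Fen} it determines an identification of fiber functors, for which the restriction $\phi$ of $\ld\psi$ to $\wh H$ is the $r$th power map on $\wh T$. As in the proof of \cite[Proposition 7.5.2]{Fen}, this identification is $W_{F'}$-equivariant by transport of structure. The $c$-group and the $L$-group agree over inertia, so $\ld\psi$ has the stated form. The kernel of $\phi$ on points is a normal subgroup meeting $\wh T$ trivially, so it is trivial.

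For (2), take $F'/F$ unramified and $B\subset P$, where $P$ defines the standard embedding $i$. The image under $\phi$ of the root group of a root $\alpha$ is a one-dimensional unipotent group normalized by $\wh T$. It is thus the root group of a positive multiple of $\alpha$, which must be $\alpha$. So $\phi$ is an isogeny onto $i(\wh H)$ that agrees with Frobenius on $\wh T$. It therefore differs from the composite of $i$ and Frobenius by $\Ad(\ol t)$, for a unique $\ol t\in\wh T/Z(\wh H)$. By equivariance $\ol t$ is fixed by $I_F$. Since $I_F$ permutes the simple roots of $\wh H$, the group $(\wh T/Z(\wh H))^{I_F}$ is connected, so $\ol t$ lifts to $\wh T^{I_F}$. After conjugating by the inverse of a lift, $\ld\psi=\Phi\circ i$ on $\wh H\rtimes I_F$.
\end{proof}

\subsection{Parameters trivial on the $\ell$-part of inertia}
Let $\ell>\dim G+1$ be a prime different from $p$, and let $I_\ell\subset I_F$ be a Sylow pro-$\ell$ subgroup. It acts trivially on the dual group of every reductive subgroup $G'\subset G$ of maximal rank. Let $u_{G'}$ be the idempotent of $G'(F)$ that selects the parameters trivial on $I_\ell$. By Example \ref{ex: trivial on D}, it is $r$-integral for every $r\ne\ell,p$.

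\begin{lemma}\label{lem: u descends}
Let $r\neq\ell,p$, let $x\in G(F)$ have $r$-power order, and put $G'=Z_G(x)^\circ$. If $\Theta\in u_G\cD(G(F))$, then the restriction of $d_x\Theta$ to $G'(F)$ lies in $u_{G'}\cD(G'(F))$.
\end{lemma}

\begin{proof}
Write $1=x_0,x_1,\dots,x_n=x$ with $x_{i+1}^r=x_i$. Let $\sC_i$ be the centralizer of $x_i$ in $G(F)$, and put $G_i=Z_G(x_i)^\circ$. Every $G_i$ contains $x$, because $x$ lies in a maximal torus. For an open pro-$p$ subgroup $K$ normalized by $x$, put
\[
V_i=\Br_{x_i}(u_G)\cdot\ol\F_r[\sC_i/K^{x_i}].
\]
This is finitely generated over $G_i(F)$. We claim that $u_{G_i}$ acts on it as $1$.

The claim is clear for $i=0$. Assume it for $i$. By \eqref{eq: Tate}, $V_{i+1}=\rT^0(V_i)$ for the action of $\sigma=\Ad(x_{i+1})$. If $\sigma$ is trivial on $G_i$, then $G_{i+1}=G_i$ and $V_{i+1}$ is a subquotient of $V_i$, so we are done. Otherwise choose a $z$-extension $\wt G_i\to G_i$ whose kernel splits over a Galois extension of degree prime to $\ell$. Its derived group is simply connected, so $\wt G_i^\sigma$ is connected. Hence $\wt G_i^\sigma$ is the preimage of $G_{i+1}$, and $\wt G_i^\sigma(F)\to G_{i+1}(F)$ is surjective. Whether a parameter is trivial on $I_\ell$ is unaffected by passage to these central extensions. By Lemma \ref{lem: psi}(1), with $F'$ the splitting field of $T$, it is also unaffected by $\Phi^{-1}\circ\ld\psi$. So Proposition \ref{prop: excursion idempotents}(2) shows that $u_{G_{i+1}}$ acts as $1$ on every irreducible quotient of $V_{i+1}$, and hence on $V_{i+1}$.

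As $K$ is arbitrary, the claim shows that restriction to $G'(F)$ carries $\cB(\Br_xu_G)$ into $\cB(\ol{u_{G'}})$. Now apply Theorem \ref{thm: second main} at the prime $r$, first to $G$ and then to $G'$.
\end{proof}

\begin{prop}\label{prop: remove s}
Let $\Theta\in u_G\cD(G(F))$ and let $h\in G(F)$ be $\ell$-regular. Let $S$ be an unramified central torus of $Z_G(h_{p'})^\circ$, and let $s\in S(F)$ have order $\ell$. Then $\Theta(she_K)=\Theta(he_K)$ for every open pro-$p$ subgroup $K$ normalized by $s$ and $h$.
\end{prop}

\begin{proof}
Put $G'=Z_G(h_{p'})^\circ$. By \S\ref{ssec: groups} it contains $h_p$. Apply Lemma \ref{lem: u descends} successively to the $r$-parts of $h_{p'}$. We obtain $\Theta'\in u_{G'}\cD(G'(F))$ with
\[
\Theta(he_K)=\Theta'(h_pe_{K\cap G'(F)})\qquad\text{and}\qquad\Theta(she_K)=\Theta'(sh_pe_{K\cap G'(F)}).
\]
It remains to see that $s$ acts trivially on every irreducible $\pi$ with $u_{G'}\pi=\pi$. The group $S(F)$ acts by a character $\omega$ whose parameter is trivial on $I_\ell$. Let $F'/F$ be an unramified extension splitting $S$. By class field theory, $\omega\circ N_{F'/F}$ kills the $\ell$-power torsion of $S(F')$. By Lang's theorem, the norm maps that torsion onto the $\ell$-power torsion of $S(F)$. So $\omega(s)=1$.
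\end{proof}

\subsection{Two auxiliary primes}\label{ssec: primes}
Return to $H=Z_G(S)$, with $S$ an unramified torus over $E$. The torus $S$ is generated by subtori $S_1,\dots,S_n$ such that the minimal polynomial of Frobenius on each $X_*(S_i)$ is cyclotomic. This gives a chain $G\supset Z_G(S_1)\supset Z_G(S_1S_2)\supset\dots\supset H$. We call $H\subset G$ \emph{elementary} if we can take $n=1$. Every step of the chain is elementary.

Given $j$ and an inertial class $\mf c$ for $G$, let $e'_{\mf c}$ be the idempotent of $H(E)$ selecting the $\pi$ with $j\circ\rho_\pi\in\mf c$. It is a finite sum of idempotents of inertial classes for $H$. For a prime $m$, let $F/E$ be the unramified extension of degree $m$ and let $\sigma$ generate $\Gal(F/E)$.

\begin{prop}\label{prop: square}
Suppose that $H\subset G$ is elementary. There are an unramified embedding $j$ and an infinite set of primes $m$, each equipped with a prime $\ell>m$ and an element $s\in S(F)$ of order $\ell$, such that for every $\mf c$ the following hold for almost all $m$ in the set.
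\begin{enumerate}
\item We have $Z_G(s)=H_F$, and $\sigma(s)$ is a power of $s$. Compact subgroups of $G(F)$ have pro-order prime to $m$, and those of $G(E)$ have pro-order prime to $\ell$.
\item There are $\sigma$-invariant idempotents $e$ of $G(F)$ and $e'$ of $H(F)$, both $\ell$-integral and $m$-integral, such that
\[
\Br_s(e)=\ol{e'}\ \text{ over }\ol\F_\ell,\qquad\Br_\sigma(e)=\ol{e_{\mf c}}\ \text{ and }\ \Br_\sigma(e')=\ol{e'_{\mf c}}\ \text{ over }\ol\F_m.
\]
\item The idempotent $u=u_{G_F}$ is $\sigma$-invariant and $\Br_\sigma(u)=1$. Both $u$ and $e$ are fixed by $\Gal(\ol\Q_\ell/\Q_\ell^{\mathrm{ur}})$.
\end{enumerate}
\end{prop}

\begin{proof}
Enumerate the number fields, and take an increasing sequence of primes whose $n$th term splits completely in the first $n$ fields. Below, $m$ is far out in this sequence. It thus splits in any given number field, and is congruent to $1$ modulo any given integer.

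\emph{Step 1: the element $s$.} Let Frobenius act on $X_*(S)$ by $w$, whose minimal polynomial is the $d$th cyclotomic polynomial. By Zsigmondy's theorem there is a prime $\ell$ modulo which $q$ has order $md$. Then $\ell>m$. Arithmetic Frobenius acts on $S[\ell]=X_*(S)\otimes\mu_\ell$ by $qw$, and $w^m=w$. So $S(F)[\ell]$ is the eigenspace of $w$ for the primitive $d$th root of unity $q^{-m}\in\F_\ell$, and $\sigma$ acts on it by a scalar. In characteristic zero the eigenspaces of $w$ are Galois conjugate, so a non-zero weight of $S$ on $\mathrm{Lie}\,G$ vanishes on none of them. This remains true modulo large $\ell$. We can therefore choose $s\in S(F)$ of order $\ell$ outside the kernels of all these weights. Then $Z_G(s)=H_F$ by \S\ref{ssec: groups}. The rest of (1) follows by embedding $G$ in a general linear group, since $q^m\equiv q$ has large order modulo $m$, and $q$ has large order modulo $\ell$.

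\emph{Step 2: the embedding $j$.} Fix an unramified embedding $j_0$ over $\ol\Q$, and elements $z_1,\dots,z_a$ of finite order representing the components of $Z(\wh H)^{I_E}$. Define $j_i$ by $j_i(\Fr)=z_ij_0(\Fr)$. For large $m$ we have $j_i(\Fr^m)=z_ij_0(\Fr^m)$, and the $z_i$ still represent the components modulo $\ell$. Let $\ld\psi$ be the dual homomorphism of $\Ad(s)$. By Lemma \ref{lem: psi}(2) there is an $i$ such that, after conjugation, $\Phi^{-1}\circ\ld\psi$ agrees with the reduction of $j_i$ on $\wh H\rtimes I_F$, and at $\Fr^m$ differs from it by an element of $(Z(\wh H)^{I_E})^\circ$. Pass to an infinite set of $m$ on which $i$ is constant, and put $j=j_i$. This choice does not involve $\mf c$.

\emph{Step 3: the idempotents.} Choose a finite quotient $\Gamma$ of $I_E$, by a subgroup normal in $W_E$, through which the action of inertia on $\wh G$ and the restrictions to inertia of the members of $\mf c$ factor. Let $Y\subset\wh G^\Gamma\times\wh G$ be the scheme of cocycles of $\Gamma\rtimes\Fr^\Z$. Then $\mf c$ is a connected component of $Y(\CC)$. Its characteristic function extends to a $\wh G$-invariant regular function $\eps$ on $\wh G^\Gamma\times\wh G$, defined over a finitely generated subring $R\subset\ol\Q$. Enlarge $R$ so that it contains $\sqrt q$, so that $j$ is defined over it, and so that $Y_R$ is flat. Then $\eps$ is idempotent on $Y_R$.

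Choose $n\geq1$ such that $\Fr^n$ acts trivially on $\Gamma$ and $\wh G$. As $m\equiv1\pmod n$, the substitution $\Fr^m\mapsto\Fr$ identifies the scheme of cocycles of $\Gamma\rtimes\Fr^{m\Z}$ with $Y$. Restriction of cocycles becomes a map $\res\co Y\to Y$. For $\rho\in Y(\CC)$, the value $c\in\wh G$ of the cocycle at $\Fr^n$ centralizes $\rho(\Gamma)$, and $\res$ multiplies $\rho(\Fr)$ by $c^{(m-1)/n}$. These centralizers have boundedly many components, so for large $m$ the map $\res$ preserves each component of $Y(\CC)$. By flatness, $\eps\circ\res=\eps$ on $Y_R$.

Let $I'\subset I_E$ be the largest closed subgroup of pro-order prime to $\ell m$, and let $D$ be the kernel of the surjection $I'\to\Gamma$. For a parameter $\rho$ of $W_F$, put
\[
\eps_F(\rho)=\begin{cases}\eps(\rho|_{I'},\rho(\Fr^m))&\text{if $\rho$ is trivial on $D$,}\\0&\text{otherwise.}\end{cases}
\]
Define $\eps_E$ on parameters of $W_E$ in the same way, using $\Fr$. Then $\eps_F(\rho|_{W_F})=\eps_E(\rho)$. By Example \ref{ex: trivial on D}, these functions and their composites with $j$ are $\ell$-algebraic and $m$-algebraic. Let $e$ and $e'$ be the idempotents attached to $\eps_F$ and $\eps_F\circ j$.

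The action of $\sigma$ on parameters of $W_F$ is conjugation by $\Fr$. It fixes the image of $\res$ up to conjugacy, so it preserves each component of $Y(\CC)$. Hence $e$ and $e'$ are $\sigma$-invariant. So is $u$, because all Sylow pro-$\ell$ subgroups of $I_F$ are conjugate.

\emph{Step 4: Brauer images.} Let $\rho$ be a parameter of $H_F$ over $\ol\F_\ell$. By Step 2, the parameters $\Phi^{-1}\circ\ld\psi\circ\rho$ and $j\circ\rho$ lie in a connected family that is constant on inertia. So $\eps_F$ takes the same value on them, and Proposition \ref{prop: excursion idempotents} gives $\Br_s(e)=\ol{e'}$.

Next regard $\sigma$ as an automorphism of $\Res_{F/E}G_F$. Its dual homomorphism induces $\rho\mapsto\rho|_{W_F}$ \cite[Proposition 7.5.2]{Fen}. The image of $R$ in $\ol\F_m$ is $\F_m$, so $\eps_F$ is invariant under $\Phi$. By Proposition \ref{prop: excursion idempotents}, $\Br_\sigma(e)$ is the reduction of $e_{\eps_E}$. In the same way $\Br_\sigma(e')$ and $\Br_\sigma(u)$ are the reductions of $e_{\eps_E\circ j}$ and of the idempotent $u_G$ of $G(E)$.

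These three idempotents are $e_{\mf c}$, $e'_{\mf c}$ and $1$, because for every complex parameter of $W_E$ the image of inertia has order prime to $\ell m$. To see this, let $N$ be the dimension of a faithful representation of a finite form of the $L$-group. An element of prime order $r\neq p$ in the image of inertia is conjugate to its $q$th power. Its eigenvalues are then permuted by the $q$th power map, so $r<q^N$.

Finally, $\Gal(\ol\Q_\ell/\Q_\ell^{\mathrm{ur}})$ fixes $R$ for large $\ell$. It commutes with $\Pi\mapsto\rho_\Pi$, as excursion operators are defined over $\Z_\ell[\sqrt q]$. So it fixes $e$ and $u$.
\end{proof}

\section{The character identity}\label{sec: identity}

\subsection{Formulation}
We prove Theorem \ref{thm: main} for all traces at once.

\begin{thm}\label{thm: traces}
There is an unramified embedding $j$ with the following property. For every inertial class $\mf c$ and every $\Theta\in e_{\mf c}\cD(G(E))$, the trace $\Theta|_{H(E)}$ agrees on $\Omega$ with an element of $e'_{\mf c}\cD(H(E))$.
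\end{thm}

Theorem \ref{thm: main} follows on taking $\Theta=\Theta_\Pi$, by Lemma \ref{lem: restriction}, (T3) and \S\ref{ssec: parameters}.

\subsection{Proof of Theorem \ref{thm: traces}}
If $H\subset G_1\subset G$, then the very regular set for $(G,H)$ lies in those for $(G,G_1)$ and $(G_1,H)$. The assertion is therefore transitive. So we may assume that $H\subset G$ is elementary and take $j$ from Proposition \ref{prop: square}. In general $j$ is the composite along the chain of \S\ref{ssec: primes}.

It suffices to prove that $\Theta|_{H(E)}(f)=0$ whenever $f$ is supported on $\Omega$ and $e'_{\mf c}f$ is a sum of commutators. For then $e'_{\mf c}f\mapsto\Theta|_{H(E)}(f)$ is a well-defined linear form on a subspace of $e'_{\mf c}\cC(H(E))$, and any extension of it will do. By (T1) we may assume that $\Theta=e_{\mf c}O_\gamma$, with $\gamma\in G(E)$ compact and strongly regular. Bernstein idempotents are defined over $\ol\Q$, since at each level they form a finite set stable under $\Aut(\CC)$. So we may also assume that $f$ and the commutators are defined over $\ol\Q$. Then
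\[
a:=\Theta|_{H(E)}(f)
\]
is an algebraic number. We will show that it reduces to zero in $\ol\F_m$ for almost all $m$ in the set of Proposition \ref{prop: square}, which forces $a=0$.

\emph{Step 1: lifting to $G(F)$.} Let $\wt O_\gamma$ be the orbital integral of $\gamma$ on $G(F)$, and let $T=Z_G(\gamma)$. The group $\mathrm H^1(\tw\sigma,T(F))$ is killed by $m$ and by the degree of the splitting field of $T$, so it vanishes. Hence the $\sigma$-fixed terms of the sum \eqref{eq: orbital} for $\wt O_\gamma$ correspond to the terms of the sum for $O_\gamma$. Corresponding volumes are congruent modulo $m$. Thus $\Br_\sigma\wt O_\gamma$ is the reduction of $O_\gamma$. Put
\[
\wt\Theta=ue\,\wt O_\gamma.
\]
This trace is $\sigma$-invariant and $\ol\Z_m$-valued, and $\Br_\sigma\wt\Theta$ is the reduction of $\Theta$.

\emph{Step 2: a symmetry.} Let $n$ be prime to $\ell$. For compact $g\in G(F)$, let $g^{[n]}$ be obtained by raising the $\ell$-part of $g$ to the $n$th power. Choose $\tau\in\Gal(\ol\Q_\ell/\Q_\ell^{\mathrm{ur}})$ raising $\ell$-power roots of unity to the $n$th power. For every irreducible $\Pi$ we have $\Theta_\Pi(g^{[n]}e_K)=\Theta_{\tau\Pi}(ge_K)$. By (T1), the rule $ge_K\mapsto g^{[n]}e_K$ therefore defines a linear operator on $\cC(G(F))$. It commutes with $ue$, since $\tau$ fixes $ue$. Its transpose fixes $\wt O_\gamma$, because $\gamma$ is $\ell$-regular and so $\wt O_\gamma(ge_K)=0$ whenever $g_\ell\ne1$. Hence
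\begin{equation}\label{eq: symmetry}
\wt\Theta(g^{[n]}e_K)=\wt\Theta(ge_K).
\end{equation}

\emph{Step 3: passing to $H(F)$ and $H(E)$.} Put $\Theta'=d_s\wt\Theta\in\cD(H(F))$. It is $\ol\Z_m$-valued by \eqref{eq: dx}. It is $\sigma$-invariant by \eqref{eq: symmetry}, since $\sigma(s)$ is a power of $s$. Theorem \ref{thm: second main} at the prime $\ell$ gives
\[
\Theta'\in\cB(\Br_se)=\cB(\ol{e'})\subset e'\cD(H(F)).
\]
The reduction $\ol f$ of $f$ is the Brauer image of a $\sigma$-invariant measure supported on compact elements of $H(F)$. Since $\Br_\sigma(e')=\ol{e'_{\mf c}}$, it follows that
\begin{equation}\label{eq: vanishing}
\Br_\sigma\Theta'(\ol f)=\Br_\sigma\Theta'(\ol{e'_{\mf c}f})=0.
\end{equation}
The last equality holds once the commutators that sum to $e'_{\mf c}f$ have $m$-integral entries.

\emph{Step 4: removing $s$.} Let $h\in\Omega$, and let $K\subset G(F)$ be an open pro-$p$ subgroup normalized by $h$, $s$ and $\sigma$. There are arbitrarily small such $K$, as these three elements lie in a compact group. The element $h$ is $\ell$-regular, and $S$ is central in $Z_G(h_{p'})^\circ\subset H$. So Proposition \ref{prop: remove s} gives
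\[
\Theta'(he_{K\cap H(F)})=\wt\Theta(she_K)=\wt\Theta(he_K).
\]
Reduce this identity to $\ol\F_m$. The left side becomes $\Br_\sigma\Theta'(he_{K\cap H(E)})$. By Step 1, the right side becomes the reduction of $\Theta(he_{K^\sigma})=\Theta|_{H(E)}(he_{K\cap H(E)})$. The measures $he_{K\cap H(E)}$ span the $\ol\Z_m$-valued measures on $\Omega$. Therefore $a$ reduces to $\Br_\sigma\Theta'(\ol f)$, which is zero by \eqref{eq: vanishing}. \qed

\section{Existence of functorial lifts}\label{sec: lifts}

In \S\ref{ssec: elliptic} and \S\ref{ssec: bounded}, $G$ is a reductive group over any $F$, and $\ell\ne p$ is large in terms of $\dim G$. A quantity is \emph{bounded}, or \emph{bounded below}, if it is so by a positive constant depending only on $\dim G$.

\subsection{Elliptic inner products}\label{ssec: elliptic}
Let $\cE(G)$ be the space of square-integrable functions on the compact, strongly regular, elliptic conjugacy classes of $G(F)$. The measure is locally $|D_G(t)|\,dt$, where $D_G$ is the Weyl discriminant. Here $dt$ gives $T(F)/A_G(F)$ volume $1$ when the maximal compact subgroup of $A_G(F)$ has volume $1$.

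Let $G(F)^0$ be the common kernel of the unramified characters, and put $n_G=[G(F):A_G(F)G(F)^0]$. This index is bounded, because the Weyl and Galois groups generate a group of automorphisms of $X_*(T)$ of bounded order. A regular elliptic element is compact exactly when it lies in $G(F)^0$. So for representations with the same unitary character on $A_G(F)$, the inner product in $\cE(G)$ is the mean of the usual elliptic pairing over $n_G$ unramified twists. The results of Kazhdan \cite{Kaz}, Arthur \cite[\S6]{Art} and Schneider--Stuhler \cite[\S III.4]{SS} thus take the following form.
\begin{enumerate}
\item[(E1)] Tempered irreducible characters span a dense subspace of $\cE(G)$ and have bounded norm. Characters from different Bernstein components are orthogonal. We write $v=\sum_{\mf s}v_{\mf s}$ for the resulting decomposition of $v\in\cE(G)$.
\item[(E2)] For supercuspidal $\tau$ and $\tau'$, the number $n_G\tw{\Theta_\tau,\Theta_{\tau'}}$ is an integer between $0$ and $n_G$. It is positive if $\tau=\tau'$.
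\item[(E3)] For each irreducible $\lambda$ there is a measure $f_\lambda$ such that $\Theta(f_\lambda)=\tw{\Theta,\Theta_\lambda}$ for every locally integrable class function $\Theta$. It is the restriction to $G(F)^0$ of the Euler--Poincar\'e function:
\[
f_\lambda=\sum_{\mf f}c_{\mf f}\,\ol{\chi_{\mf f}}\,e_{J_{\mf f}},\qquad n_Gc_{\mf f}\in\Z.
\]
Here $\mf f$ runs over facets of any one chamber of the reduced building, and $J_{\mf f}$ is the stabilizer of $\mf f$ in $G(F)^0$. The character $\chi_{\mf f}$ is that of $J_{\mf f}$ on $\lambda^{U_{\mf f}}$, twisted by the orientation character, where $U_{\mf f}$ is a canonical congruence subgroup.
\end{enumerate}
By (E1) and (T1), the class of $f_\lambda$ lies in $e_{\mf s}\cC(G(F))$, where $\mf s$ is the component of $\lambda$.

Fix a bounded integer $N\geq 1$ divisible by $n_M$ for all reductive $M$ with $\dim M\le\dim G$. Call $v\in\cE(M)$ \emph{arithmetic} if $N\tw{v,\Theta_\lambda}\in\Z$ for all irreducible $\lambda$. By (E1), each non-zero $v_{\mf s}$ then has norm bounded below. For any $v\ne0$, let $\max(v)$ be the set of $\mf s$ for which $\|v_{\mf s}\|$ is largest.

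\begin{lemma}\label{lem: max}
Let $v$ be the mean of finitely many arithmetic vectors of bounded norm. If $\|v\|$ is bounded below, then $\max(v)$ has bounded size.
\end{lemma}

\begin{proof}
An arithmetic vector of bounded norm has boundedly many non-zero components. By the triangle inequality, $\sum_{\mf s}\|v_{\mf s}\|$ is bounded. Since $\|v\|^2\le\sup_{\mf s}\|v_{\mf s}\|\cdot\sum_{\mf s}\|v_{\mf s}\|$, the supremum is bounded below. It can therefore be attained only boundedly often.
\end{proof}

\subsection{A bounded correspondence}\label{ssec: bounded}
Call $H\subset G$ an \emph{$\ell$-Levi subgroup} if $H=Z_G(Q)$ for a finite abelian $\ell$-subgroup $Q\subset G(F)$. For an $\ell$-integral idempotent $e$ of $G(F)$, let $e_H$ be the lift of $\Br_Q(e)$ given by Lemma \ref{lem: lifting}. It does not depend on $Q$, as $\Br_Q$ is restriction of functions to $H(F)$. We say that components $\mf s$ of $G(F)$ and $\mf t$ of $H(F)$ are \emph{associated} if, for every such $e$, we have $\mf s\subset e$ exactly when $\mf t\subset e_H$. This relation is transitive along chains of $\ell$-Levi subgroups.

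Let $\chi\co\ol\F_p^\times\to\CC^\times$ be a character whose kernel is the subgroup of elements of order prime to $\ell$. For compact $h\in H(F)$, put
\[
\eta_\chi(h)=\prod_i(1-\chi(\ol a_i)),
\]
where the $\ol a_i$ are the reductions of the eigenvalues of $h$ on $\mathrm{Lie}\,G/\mathrm{Lie}\,H$. This depends only on $h_\ell$, and it is non-zero exactly when $Z_G(h_\ell)\subset H$. In that case $h\in\Omega(H(F))$ and $|D_G(h)|=|D_H(h)|$. The eigenvalues come in inverse pairs, so $0\le\eta_\chi\le2^{\dim G}$. By \cite[Theorem 1]{Gre}, $\eta_\chi$ is a virtual character of each compact open subgroup of $H(F)$.

As $\chi$ varies, the $\eta_\chi$ form one finite Galois orbit. Let $\eta$ be their mean. The mean of the conjugates of a totally positive algebraic integer is at least $1$, so
\begin{equation}\label{eq: eta}
\eta\ge1\ \text{ on the common support of the }\eta_\chi.
\end{equation}

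\begin{lemma}\label{lem: eta}
Suppose that $A_H=A_G$. Let $\Pi$ and $\lambda$ be irreducible representations of $G(F)$ and $H(F)$. Then $N\tw{\eta_\chi\Theta_\Pi,\Theta_\lambda}$, computed in $\cE(H)$, is an integer. If it is non-zero, then the components of $\Pi$ and $\lambda$ are associated.
\end{lemma}

\begin{proof}
The inner product is $\Theta'(f_\lambda)$, where $\Theta'=\eta_\chi\cdot\Theta_\Pi|_{H(F)}$. Let $K\subset G(F)$ be a small open pro-$p$ subgroup normalized by $J_{\mf f}$. By Lemma \ref{lem: restriction}, $\Theta'(\ol{\chi_{\mf f}}e_{J_{\mf f}})$ is the inner product on $J_{\mf f}$ of $\chi_{\mf f}$ with the virtual character $h\mapsto\eta_\chi(h)\tr(h\mid\Pi^K)$. This proves the first assertion.

Suppose that $e\Pi=\Pi$, and let $x\in H(F)$ have $\ell$-power order. If $\eta_\chi(x)=0$, then $d_x\Theta'=0$. Otherwise $Z_G(x)=Z_H(x)$, so that $\Br_x(e)=\Br_x(e_H)$ and $d_x\Theta'=\eta_\chi(x)\,d_x\Theta_\Pi$. Theorem \ref{thm: second main}, applied to $G$ and then to $H$, gives $e_H\Theta'=\Theta'$. So $\Theta'(f_\lambda)\ne0$ implies $e_H\lambda=\lambda$. The same argument applies to $1-e$.
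\end{proof}

\begin{prop}\label{prop: bounded}
To each $\ell$-Levi subgroup $H\subset G$ and each component $\mf t$ of $H(F)$ one can attach a non-empty set $\cS(G,H,\mf t)$, of bounded size, of components of $G(F)$ associated with $\mf t$. The construction commutes with isomorphisms of triples $(F,G,H)$, including those that act non-trivially on $F$.
\end{prop}

\begin{proof}
We use induction on $\dim G+\dim H$. In each case the definition is visibly compatible with isomorphisms.

\emph{Case 1: $\mf t$ is not supercuspidal, or $A_H\ne A_G$.} Let $\mf t$ be induced from a supercuspidal component $\mf t_L$ of a Levi subgroup $L\subset H$. The pair $(L,\mf t_L)$ is unique up to conjugacy. Put $M=Z_G(A_L)$, so that $L=M\cap H$ is an $\ell$-Levi subgroup of $M$. Let $\cS(G,H,\mf t)$ consist of the components induced from $\cS(M,L,\mf t_L)$. They are associated with $\mf t$, since $(e^M)_L=(e_H)^L$ by Lemma \ref{lem: parabolic}.

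In the remaining cases $A_H=A_G$ and $\mf t$ is supercuspidal. Its members have a common character $\theta\in\cE(H)$, whose norm is bounded above and below by (E2). We discard the classes that are not strongly regular in $G$, which have measure zero.

\emph{Case 2: $\theta(\gamma)\ne0$ for some $\gamma$ such that $\gamma_\ell$ is not central in $H$.} Let $\mathcal L$ be the set of $H(F)$-conjugacy classes of the groups $L=Z_H(\gamma_\ell)$, for all such $\gamma$. Each $L$ is a proper $\ell$-Levi subgroup of $H$ with $A_L=A_H$. Form $\eta_\chi$ and $\eta$ for the pair $L\subset H$. The vectors $\eta_\chi\theta\in\cE(L)$ are non-zero, and arithmetic by Lemma \ref{lem: eta}, so their norms are bounded below. By \eqref{eq: eta}, so is the norm of their mean $v_L=\eta\theta$.

Consider the map to classes of $H(F)$ from the disjoint union, over $\mathcal L$, of the sets of classes of $L(F)$ on which $\eta\neq0$. It preserves the measures locally. Its fibers have bounded size, because a maximal torus lies in boundedly many reductive subgroups. Hence the $\|\eta_\chi\theta\|$ and $\sum_L\|v_L\|^2$ are bounded. So $\mathcal L$ has bounded size, and by Lemma \ref{lem: max} so does each $\max(v_L)$. The members of $\max(v_L)$ are associated with $\mf t$ by Lemma \ref{lem: eta}. We put
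\[
\cS(G,H,\mf t)=\bigcup_{L\in\mathcal L}\ \bigcup_{\mf t_L\in\max(v_L)}\cS(G,L,\mf t_L).
\]

\emph{Case 3: $\theta$ is supported on the $\gamma$ such that $\gamma_\ell$ is central in $H$.} Form $\eta_\chi$ and $\eta$ for the pair $H\subset G$. On the support of $\eta$, the map from classes of $H(F)$ to classes of $G(F)$ preserves the measures locally and has fibers of size at most $|W|$. Let $v_\chi\in\cE(G)$ be the sum of $\eta_\chi\theta$ along the fibers. Its norm is bounded, and
\[
\tw{\Theta_\Pi,v_\chi}=\tw{\eta_\chi\Theta_\Pi,\theta}
\]
for all $\Pi$. By Lemma \ref{lem: eta}, $v_\chi$ is arithmetic, and every component occurring in it is associated with $\mf t$. Let $v$ be the mean of the $v_\chi$, and put $\cS(G,H,\mf t)=\max(v)$. By Lemma \ref{lem: max}, it remains to bound $\|v\|$ below.

Let $A$ be the finite group of elements of $\ell$-power order in the center of $H(F)$, and put $A^*=\{x\in A:Z_G(x)=H\}$. Every root of $G$ outside $H$ is non-trivial on $A$, so $|A\setminus A^*|\le|A|\dim G/\ell$. Put
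\[
\vartheta=\sum_{w\in N_{G(F)}(H)/H(F)}\theta^w.
\]
By (E2) we have $\|\vartheta\|\ge\|\theta\|$. Each $|\theta^w|$ is invariant under translation by $A$, and is supported where $\gamma_\ell\in A$. So the part of $\vartheta$ on which $\gamma_\ell\notin A^*$ has norm at most $|W|(\dim G/\ell)^{1/2}\|\theta\|$. As $\ell$ is large, the part on which $\gamma_\ell\in A^*$ has norm at least $\|\theta\|/2$.

Suppose that $\gamma_\ell\in A^*$. If $g^{-1}\gamma g$ lies in the support of $\eta\theta$, then $g^{-1}\gamma_\ell g\in A^*$, so $g$ normalizes $H$. The function $\eta$ is invariant under this normalizer. Therefore $v(\gamma)=\eta(\gamma)\vartheta(\gamma)$, and \eqref{eq: eta} gives $\|v\|^2\ge\|\theta\|^2/(4|W|)$.
\end{proof}

\subsection{Descent to $E$}
Let $G$ again be defined over $E$. Let $F/E$ be unramified of prime degree $m$, with Galois group $\tw\sigma$. Assume that $m$ is large in terms of $\dim G$, and that compact subgroups of $G(F)$ have pro-order prime to $m$. For such a \emph{banal} prime, every Bernstein idempotent $e_{\mf s}$ of $G(F)$ is $m$-integral \cite{DHKMb}.

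\begin{lemma}\label{lem: descent}
Let $e$ be a $\sigma$-invariant idempotent of $G(F)$. Then $\Br_\sigma(e)\neq0$ if and only if $e$ contains a $\sigma$-stable Bernstein component.
\end{lemma}

\begin{proof}
If $e$ contains no stable component, then it is a sum of free orbits of $m$-integral idempotents, so $\Br_\sigma(e)=0$.

Conversely, let $\mf s\subset e$ be stable, induced from a supercuspidal representation $\tau$ along $P=MU$. The automorphism $\sigma$ fixes a point of the reduced building of $G(F)$. A compact group permutes the chambers around that point transitively, so their number is prime to $m$, and one of them is $\sigma$-stable. It has fewer than $m$ facets, so all of them are stable. In particular $\sigma$ preserves a special maximal compact subgroup $J$. There are fewer than $m$ conjugacy classes of parabolic subgroups of $G(F)$, so $\sigma$ preserves the class of $P$. The group $J$ acts transitively on this class and has pro-order prime to $m$. By Glauberman's lemma on coprime actions, the class has a $\sigma$-fixed member. We may therefore assume that $P$ and $M$ are defined over $E$.

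At most $|W|$ supercuspidal components of $M(F)$ induce to $\mf s$, so that of $\tau$ is $\sigma$-stable. The restriction $\Theta\in\cD(M(F))$ of its character is then $\sigma$-invariant. It is $\ol\Z_m$-valued, since each $\Theta(ge_K)$ is a sum of roots of unity. Form $f_\tau$ using a $\sigma$-stable chamber for $M(F)$, which exists by the argument above. Then $f_\tau$ is also $\sigma$-invariant and $\ol\Z_m$-valued. Now
\[
\Theta(e^Mf_\tau)=\Theta(f_\tau)=\tw{\Theta_\tau,\Theta_\tau}
\]
is an $m$-adic unit by (E2). Applying $\Br_\sigma$ shows that $\Br_\sigma(e^M)\ne0$. By Lemma \ref{lem: parabolic}, $\Br_\sigma(e)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lifts}]
The first assertion is transitive, so we may assume that $H\subset G$ is elementary. Let $\mf c$ be the inertial class of $j\circ\rho_\pi$. Then $e'_{\mf c}\ne0$, and we must show that $e_{\mf c}\ne0$. Take $m$, $\ell$, $s$, $e$ and $e'$ as in Proposition \ref{prop: square}, with $m$ large.

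Since $\Br_\sigma(e')=\ol{e'_{\mf c}}\ne0$, Lemma \ref{lem: descent} gives a $\sigma$-stable component $\mf t\subset e'$. The group $H_F=Z_G(s)$ is an $\ell$-Levi subgroup, and $e'=e_{H_F}$. By Proposition \ref{prop: bounded}, $\cS(G_F,H_F,\mf t)$ is a non-empty $\sigma$-stable set of components contained in $e$. It has fewer than $m$ members, so $\sigma$ fixes each of them. Lemma \ref{lem: descent} now gives $\ol{e_{\mf c}}=\Br_\sigma(e)\neq0$.

The second assertion follows by \S\ref{ssec: parameters}, since a representation with irreducible parameter is supercuspidal by compatibility with parabolic induction.
\end{proof}

\end{document}
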